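\documentclass[11pt]{article}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{sublemma}[definition]{Sublemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}

\def\H{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Rm{{\mathcal R}}
\def\epsilon{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\reg}{\mathrm{reg}}

\title{Convex Cauchy hypersurfaces: total curvature\\ and the Weyl problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact hyperbolic manifold of dimension $d\geq 3$. The boundaries of Fuchsian convex bodies, and more generally the convex Cauchy hypersurfaces of the flat space-times over $M$, have total Gauss curvature $\vol(M)$. We extend the Gauss curvature to an intrinsic function, defined for every metric of non-positive curvature.

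We prove that for every locally CAT(0) metric on a compact manifold homotopy equivalent to $M$, the total curvature of the smooth part is at most $\vol(M)$. This leads to a solution of the smooth Weyl problem in every dimension $d\geq3$: a metric is induced on a strictly convex Cauchy hypersurface of a flat space-time if and only if its curvature operator is negative and it achieves equality. Sharp inequalities follow for polyhedral metrics and for convex hypersurfaces of curved space-times.
\end{abstract}

\tableofcontents

\section{Introduction}

Two questions lie behind this paper. Both concern the convex hypersurfaces of Minkowski space that are invariant under a Fuchsian group $\Gamma$, whose Brunn--Minkowski theory was set up by Fillastre \cite{Fil13}, or under an affine deformation of $\Gamma$. Their quotients are the convex Cauchy hypersurfaces of the flat space-times studied in \cite{Mes07,Bar05,Bon05}. Definitions are given in the next section. Let $M=\H^d/\Gamma$. The Gauss map of such a hypersurface $N$ covers $M$ once, so the Gauss curvature $\kappa$ satisfies
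\begin{equation}\label{eq:GB}
\int_N\kappa=\vol(M).
\end{equation}

The first question is the Weyl problem: which metrics are induced on these hypersurfaces? The Minkowski problem, where the curvature is prescribed, is solved in every dimension \cite{OS83,BF17}; see \cite{Abl26} for a recent extension. The Weyl problem is well understood for $d=2$. Every metric of negative curvature is realized \cite{LS00}, and so are polyhedral \cite{Fil11} and general CAT(0) metrics \cite{FS19}; see also \cite{Smi20}. In this dimension \eqref{eq:GB} is the Gauss--Bonnet formula, which is no obstruction. For $d\geq3$ the problem is overdetermined, and the usual criterion is local: one solves the Gauss equation and then checks the Codazzi equation, see \cite{LW99,BIS19}. We show that this system can be replaced by the single equation \eqref{eq:GB}. We define an intrinsic function $\kappa$, which is the Gauss curvature when the metric is realized. Then \emph{a smooth metric is realized by a strictly convex hypersurface if and only if its curvature operator is negative and \eqref{eq:GB} holds} (Theorem~\ref{thm:weyl}).

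The second question is what becomes of \eqref{eq:GB} for the other metrics. The answer is our main result (Theorem~\ref{thm:main}): \emph{for every $d\geq3$ and every locally CAT(0) metric on a compact manifold $N$ homotopy equivalent to $M$,}
\begin{equation}\label{eq:main}
\int_{N_\reg}\kappa\leq\vol(M),
\end{equation}
where $N_\reg$ is the smooth part of $N$. So the hypersurfaces of \cite{Fil13} maximize an intrinsic functional among all non-positively curved metrics. Singularities are allowed, and this gives an inequality for polyhedral metrics (Theorem~\ref{thm:pol}), which is sharp on the metrics of \cite{CDM97} and on all Fuchsian convex polyhedra. We also obtain a Lorentzian counterpart of the total curvature problem for convex hypersurfaces of Cartan--Hadamard manifolds (see \cite{GS26} for that problem), with the sign reversed (Corollary~\ref{cor:spacetime}).

Let us recall the closest earlier results. If the sectional curvature is at most $-1$ then $\kappa\geq1$, so \eqref{eq:main} contains the bound $\vol(N)\leq\vol(M)$ of Besson, Courtois and Gallot \cite{BCG99}. That bound is sharp only for the hyperbolic metric, whereas \eqref{eq:main} is sharp on an infinite dimensional family. For smooth metrics in dimension $3$, $\int\kappa$ is the volume of the Einstein tensor. Chow and Hamilton \cite{CH04} proved that it is non-decreasing along their cross curvature flow, so this case of \eqref{eq:main} would follow from the conjectured convergence of the flow. The flow is known to converge when it starts from a hypersurface of Minkowski space \cite{ACFM15}. Bryan, Ivaki and Scheuer \cite[Theorem 4.15]{BIS19} observed that these are exactly the metrics where the functional is stationary along the flow. Our Lemma~\ref{lem:variation} is a higher dimensional version of these computations. The flow is particular to dimension $3$, and our concern here is with arbitrary dimensions and singular metrics.

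The proof of \eqref{eq:main} combines two tools, neither of which is ours. The first is the integral of the trace norm of the differential. It was introduced for maps between surfaces by Trapani and Valli \cite{TV95}, and it is related to Codazzi tensors and to Minkowski space in \cite{Smi20,BMS19}. The second is the Dirac operator with a potential \cite{Cal78,Wit82}. Its use in scalar curvature estimates, and the role of the trace norm in such estimates, are familiar, see \cite{Zei22,Bre24}. The point here is that for a minimizing map the leading terms of the Lichnerowicz formula cancel, and what remains is the curvature of the target. No regularity theory for the minimizer is needed.

Section~\ref{sec:def} defines $\kappa$ and states the main inequality. The consequences for smooth metrics are drawn in Section~\ref{sec:reg}, and those for polyhedral metrics in Section~\ref{sec:pol}. The inequality is proved in Section~\ref{sec:gen}, which does not use Sections~\ref{sec:reg} and~\ref{sec:pol}.

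\section{Definitions}\label{sec:def}

\subsection{Convex Cauchy hypersurfaces}

We always assume $d\geq3$. The hyperbolic space $\H^d$ is the set of future unit time-like vectors of the Minkowski space $\R^{d,1}$. As in \cite{Fil13}, a \emph{Fuchsian group} $\Gamma$ is a group of linear isometries acting freely, properly and cocompactly on $\H^d$. We fix one and set $M=\H^d/\Gamma$. An \emph{affine deformation} of $\Gamma$ is a group of isometries of $\R^{d,1}$ that is mapped isomorphically onto $\Gamma$ by taking linear parts.

\begin{definition}
A \emph{$C^\infty_+$ convex Cauchy hypersurface} is the quotient, by an affine deformation of $\Gamma$, of an invariant smooth space-like entire graph whose second fundamental form $b$ is positive definite and whose Gauss map is a diffeomorphism onto $\H^d$.
\end{definition}

When the translation parts vanish, the graph bounds a Fuchsian convex body.

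We denote by $\Rm$ the \emph{opposite} of the Riemann tensor, so that
$$\Rm(v,w):=\Rm(v,w,v,w)=-\sec(v,w)\,|v\wedge w|^2 .$$
The curvature operator is \emph{negative} if $\Rm$ is a positive definite form on bivectors. For a symmetric form $b$ we put $(\Lambda^2b)_{ijkl}=b_{ik}b_{jl}-b_{il}b_{jk}$. The Gauss equation in $\R^{d,1}$ reads $\Rm=\Lambda^2b$. The Gauss curvature $\det b$ is the Jacobian of the Gauss map, which gives \eqref{eq:GB}.

\subsection{Intrinsic Gauss curvature}

Let $x$ be a point of a Riemannian $d$-manifold where the sectional curvature is non-positive. A positive definite contravariant symmetric tensor at $x$ can be written $\theta=\sum v_i\otimes v_i$ for some basis $(v_i)$. Then $\det\theta=|v_1\wedge\dots\wedge v_d|^2$, and we set
$$S(\theta)=\Rm_{ijkl}\theta^{ik}\theta^{jl}=\sum_{i\neq j}\Rm(v_i,v_j).$$

\begin{definition}
The \emph{intrinsic Gauss curvature} $\kappa(x)$ is the largest number such that
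\begin{equation}\label{eq:kappa}
S(\theta)\geq d(d-1)\big(\kappa(x)\det\theta\big)^{2/d}\qquad\text{for all }\theta>0.
\end{equation}
\end{definition}

The function $\kappa$ is non-negative and upper semi-continuous.

\begin{lemma}\label{lem:shape}
Where the sectional curvature is negative, there is a unique $\theta>0$ with $S(\theta)=d(d-1)$ for which \eqref{eq:kappa} is an equality. It depends smoothly on the curvature tensor. The form $b=\theta^{-1}$ satisfies $\kappa=\det b$ and
\begin{equation}\label{eq:contracted}
\theta^{jl}\Rm_{ijkl}=(d-1)b_{ik}.
\end{equation}
\end{lemma}
\begin{proof}
We minimize $S$ on $\{\det\theta=1\}$. If $\theta_1\geq\theta_2\geq\dots$ are the eigenvalues of $\theta$, then $S(\theta)\geq c\,\theta_1\theta_2\geq c\,\theta_1^{(d-2)/(d-1)}$, so $S$ is proper. The curves $\sum e^{ta_i}v_i\otimes v_i$ with $\sum a_i=0$ join any two points and have all possible initial velocities. Along them $S=\sum e^{t(a_i+a_j)}\Rm(v_i,v_j)$. As $d\geq3$, the second derivative is positive unless all $a_i$ vanish. So the minimum is unique and non-degenerate, hence smooth in $\Rm$. After rescaling, \eqref{eq:contracted} is the Lagrange equation.
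\end{proof}

We call this $b$ the \emph{intrinsic second fundamental form}. The names are justified by the next lemma.

\begin{lemma}\label{lem:egregium}
Let $b$ be positive definite and suppose that $\Rm(v,w)\geq(\Lambda^2b)(v,w,v,w)$ for all $v,w$. Then $\kappa\geq\det b$, with equality if and only if $\Rm=\Lambda^2b$. In that case $b$ is the intrinsic second fundamental form.
\end{lemma}
\begin{proof}
Let $\lambda_i$ be the eigenvalues of $b\theta$. Then
$$S(\theta)\geq\sum_{i\neq j}\lambda_i\lambda_j\geq d(d-1)(\det b\,\det\theta)^{2/d},$$
so $\kappa\geq\det b$. If $\Rm=\Lambda^2b$, both inequalities are equalities for $\theta=b^{-1}$. Conversely, if $\kappa=\det b$, the first inequality is an equality for the tensor $\theta$ of Lemma~\ref{lem:shape}. Every plane is spanned by two vectors of a basis with $\theta=\sum v_i\otimes v_i$. So $\Rm$ and $\Lambda^2b$ agree on all planes, hence are equal.
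\end{proof}

For $d=3$, every negatively curved tensor has the form $\Lambda^2b$, and $\kappa$ is the square root of the determinant of the Einstein tensor.

\subsection{CAT(0) models}

\begin{definition}
A \emph{CAT(0) model} of $M$ is a compact connected topological $d$-manifold $N$ without boundary, with fundamental group $\Gamma$, endowed with a locally CAT(0) length metric. Its \emph{smooth part} $N_\reg$ is the set of points having a neighborhood isometric to an open set of a smooth Riemannian manifold.
\end{definition}

The universal cover $X$ of $N$ is a proper CAT(0) space, so $N$ is homotopy equivalent to $M$. We refer to \cite{BH99} for CAT(0) geometry. On $N_\reg$ the sectional curvature is non-positive, so $\kappa$ is defined there.

\begin{theorem}\label{thm:main}
For every CAT(0) model $N$ of $M$,
$$\int_{N_\reg}\kappa\leq\vol(M).$$
\end{theorem}

The proof is in Section~\ref{sec:gen}.

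\section{$C^\infty_+$ case}\label{sec:reg}

\subsection{First variation of the total curvature}

Let $g$ be a smooth metric of negative sectional curvature on a compact manifold $N$. Let $b=\theta^{-1}$ be its intrinsic second fundamental form and $\nabla$ its Levi-Civita connection. In the lemma below, components and norms are taken in a frame which is \emph{orthonormal for $b$} at the point considered, and repeated indices are summed. We set
$$C_{ijk}=\nabla_ib_{jk},\qquad T_{ijk}=C_{ijk}-C_{jik},\qquad \alpha_k=T_{kii}.$$
The Codazzi equation is $T=0$.

\begin{lemma}\label{lem:variation}
For $g_s=g+2sb$,
\begin{equation}\label{eq:variation}
\frac{d}{ds}\Big|_{s=0}\int_N\kappa_{g_s}\,dv_{g_s}=\frac1{d-1}\int_N\Big(\frac12|T|^2-|\alpha|^2\Big)\kappa\,dv_g .
\end{equation}
If the curvature operator of $g$ is negative, the integrand is positive wherever $T\neq0$.
\end{lemma}
\begin{proof}
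The usual formula for the variation of the curvature tensor (see \cite[Section~3]{CH04}) gives
$$\Rm'_{ijkl}=\nabla_iT_{klj}-\nabla_jT_{kli}+g^{pq}(\Rm_{ijpl}b_{qk}+\Rm_{ijkp}b_{ql}).$$
By \eqref{eq:contracted}, the variation of $S$ at fixed $\theta$ is
$$S'=2\theta^{ik}\theta^{jl}\nabla_iT_{klj}+2(d-1)\tr_gb.$$
In coordinates, $\kappa\,dv$ is the minimum over $\theta$ of
$$\Big(\frac{S(\theta)}{d(d-1)}\Big)^{d/2}\det(\theta^{ij})^{-1}\det(g_{ij})^{-1/2}\,dx .$$
So we can differentiate it at fixed $\theta$, and we find
$$(\kappa\,dv)'=\Big(\frac{S'}{2(d-1)}-\tr_gb\Big)\kappa\,dv=\frac{1}{d-1}\,\kappa\,\theta^{ik}\theta^{jl}\nabla_iT_{klj}\,dv.$$
We have $\nabla_i\kappa=\kappa C_{imm}$ and $\nabla_i\theta^{jl}=-C_{ijl}$, hence
$$\nabla_i(\kappa\,\theta^{ik}\theta^{jl})=\kappa\,(\alpha_k\delta_{jl}-C_{kjl}).$$
As $C_{kjl}T_{klj}=\frac12|T|^2$, an integration by parts gives \eqref{eq:variation}.

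Differentiating \eqref{eq:contracted} gives
$$\nabla_m\Rm_{ijkj}=(d-1)C_{mik}+C_{mjl}\Rm_{ijkl}.$$
We insert this in the contracted Bianchi identity $\nabla_m\Rm_{ijij}=2\nabla_i\Rm_{mjij}$. The left side is $2(d-1)C_{mii}$ and the right side is $2(d-1)C_{imi}+2C_{ijl}\Rm_{ijml}$. Therefore
\begin{equation}\label{eq:bianchi}
(d-1)\alpha_m=\tfrac12\,T_{ijl}\Rm_{ijml}.
\end{equation}

Suppose that the curvature operator is negative. Use $b$ to view $\Rm$ as a symmetric operator on $\Lambda^2\simeq\mathfrak{so}(d)$, with orthonormal eigenvectors $\Xi_a$ and eigenvalues $\lambda_a>0$. By \eqref{eq:contracted} its Ricci contraction is $(d-1)\mathrm{Id}$. The Gallot--Meyer formula \cite{GM75} for the curvature term of the Weitzenb\"ock formula on $2$-forms then reads
$$2(d-1)|\omega|^2-2\langle\Rm\omega,\omega\rangle=\sum_a\lambda_a\big|[\Xi_a,\omega]\big|^2 .$$
The right side is positive for $\omega\neq0$, since $\mathfrak{so}(d)$ has no center. So all $\lambda_a$ lie in $(0,d-1)$, and
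$$\sum_{i,j,l}\Rm_{ij1l}^2=2\sum_l|\Rm(e_1\wedge e_l)|^2<2(d-1)\sum_l\Rm_{1l1l}=2(d-1)^2.$$
Choose the frame so that $\alpha$ is a multiple of $e_1$. Then \eqref{eq:bianchi} and the Cauchy--Schwarz inequality give $|\alpha|^2<\frac12|T|^2$ when $T\neq0$.
\end{proof}

\subsection{Smooth Weyl Theorem}

\begin{theorem}\label{thm:weyl}
Let $g$ be a smooth metric on a compact connected $d$-manifold $N$ with fundamental group $\Gamma$. Then $(N,g)$ is isometric to a $C^\infty_+$ convex Cauchy hypersurface if and only if its curvature operator is negative and
$$\int_N\kappa=\vol(M).$$
The hypersurface is then unique up to isometries of $\R^{d,1}$.
\end{theorem}
\begin{proof}
The conditions are necessary by the Gauss equation, Lemma~\ref{lem:egregium} and \eqref{eq:GB}. The same lemma shows that $g$ determines the second fundamental form, which gives uniqueness.

Suppose that the conditions hold. For small $|s|$ the metric $g+2sb$ is negatively curved. By Theorem~\ref{thm:main} its total curvature is maximal at $s=0$. Lemma~\ref{lem:variation} gives $T=0$, so $b$ satisfies the Codazzi equation.

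View $b$ as an endomorphism and let $\hat g=g(b\,\cdot,b\,\cdot)$. By the Codazzi equation, the Levi-Civita connection of $\hat g$ is $b^{-1}\nabla b$. Hence
\begin{equation}\label{eq:third}
\hat\Rm(v,w,v',w')=\Rm(v,w,bv',bw').
\end{equation}
If $(E_j)$ is orthonormal for $\hat g$, then $\sum E_j\otimes bE_j=\theta$. So \eqref{eq:contracted} says that the Ricci tensor of $\hat g$ is $-(d-1)\hat g$. By Bishop's theorem the volume entropy $h(\hat g)$ is at most $d-1$. Moreover $\vol(\hat g)=\int\det b=\vol(M)$.

The theorem of Besson, Courtois and Gallot \cite{BCG95} states that $h(\hat g)^d\vol(\hat g)\geq(d-1)^d\vol(M)$ for every metric on a compact manifold homotopy equivalent to $M$, with equality only for constant curvature. (Pass to the orientation covers if necessary.) So $\hat g$ is hyperbolic, and \eqref{eq:third} becomes $\Rm=\Lambda^2b$.

The Gauss and Codazzi equations hold, so the universal cover of $N$ has an equivariant space-like isometric immersion in $\R^{d,1}$ with second fundamental form $b$. It is complete, hence an entire graph. Its Gauss map is a local isometry from the complete metric $\hat g$ to $\H^d$, hence a diffeomorphism. So the linear parts form a Fuchsian group isomorphic to $\Gamma$. It is conjugate to $\Gamma$ by Mostow rigidity.
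\end{proof}

\subsection{Curved space-times}

\begin{corollary}\label{cor:spacetime}
Let $N$ be a compact connected space-like hypersurface of a Lorentzian $(d+1)$-manifold, with fundamental group $\Gamma$ and positive definite second fundamental form $b$. Suppose that the ambient sectional curvature is non-positive on the planes tangent to $N$. Then
$$\int_N\det b\leq\vol(M).$$
Equality holds if and only if the two fundamental forms of $N$ are those of a $C^\infty_+$ convex Cauchy hypersurface of a flat space-time.
\end{corollary}
\begin{proof}
By the Gauss equation, Lemma~\ref{lem:egregium} applies and $\det b\leq\kappa$. The inequality follows from Theorem~\ref{thm:main}. In case of equality the continuous functions $\kappa$ and $\det b$ agree, so $\Rm=\Lambda^2b$. The curvature operator is then negative, and Theorem~\ref{thm:weyl} applies. The converse is \eqref{eq:GB}.
\end{proof}

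\section{Polyhedral case}\label{sec:pol}

Let $P$ be a compact convex polytope of $\H^d$ with non-empty interior. Let $C(P)$ be the convex cone of $\R^{d,1}$ whose set of inward unit normals is $P$. Its boundary is a space-like polyhedral hypersurface. We say that a vertex $v$ of a piecewise Euclidean manifold has \emph{Gauss image} $P$ if a neighborhood of $v$ is isometric to a neighborhood of the apex in $\partial C(P)$. This means that the link of $v$ is the polar dual of $P$.

\begin{theorem}\label{thm:pol}
Let $N$ be a piecewise Euclidean CAT(0) model of $M$, and let $V$ be a set of vertices having Gauss images $P_v$. Then
$$\sum_{v\in V}\vol(P_v)\leq\vol(M).$$
\end{theorem}

Equality holds for the boundary of every Fuchsian convex polyhedron, because its Gauss images tile $M$.

\begin{proof}
We round off the vertices. Use the Klein model, and move $P=P_v$ so that it contains the origin in its interior. Then $\partial C(P)$ is the graph of $f(\xi)=\max_a a\cdot\xi$, where $a$ runs over the vertices of $P$. For $0<\epsilon<1$ and $c>0$ let
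$$\varphi(\xi)=c+(1-\epsilon)\log\sum_ae^{a\cdot\xi}.$$
This function has positive definite Hessian, and its gradient is a diffeomorphism onto the interior of $(1-\epsilon)P$. The open set $U=\{\varphi>f\}$ is bounded, and it exhausts $\R^d$ as $c\to\infty$. Over $U$, the graph of $\max(f,\varphi)$ is smooth. By Lemma~\ref{lem:egregium} its total curvature is the hyperbolic volume of $\nabla\varphi(U)$, which can be made arbitrarily close to $\vol(P)$.

After a homothety, this graph differs from $\partial C(P)$ only in a small neighborhood of the apex. We can therefore substitute it for a neighborhood of $v$, for each $v\in V$. By Sublemma~\ref{sub:cat} the result is again a CAT(0) model. Apply Theorem~\ref{thm:main} to it.
\end{proof}

\begin{sublemma}\label{sub:cat}
Let $f:\R^d\to\R$ be convex, with Lipschitz constant less than $1$. The length metric induced on its graph in $\R^{d,1}$ is CAT(0).
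\end{sublemma}
\begin{proof}
The graphs of the mollifications $f_n$ of $f$ are complete, simply connected and non-positively curved. The CAT(0) condition passes to limits, so it suffices to show that their distances, seen on $\R^d$, converge to that of $f$.

Let $\xi(t)$ be a Lipschitz curve. For almost every $t$ we have $(f\circ\xi)'=a\cdot\xi'$ for every subgradient $a$ of $f$ at $\xi(t)$. Hence $(f_n\circ\xi)'\to(f\circ\xi)'$ almost everywhere, and the lengths converge. This bounds the upper limit of the distances.

The acceleration of a geodesic of the graph of $f_n$ is a non-negative multiple of $(\nabla f_n,1)$. So for geodesics joining the points above two given points of $\R^d$, the velocities have uniformly bounded variation. Along a subsequence they converge almost everywhere. The limit curve lies in the graph of $f$, and its length is the limit of the lengths. This bounds the lower limit.
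\end{proof}

In dimension $3$, the theorem of Rivin and Hodgson \cite{RH93} says that a vertex has a Gauss image exactly when its link has a metric with all cone angles and all closed geodesics larger than $2\pi$. The Gauss image is then unique. So Theorem~\ref{thm:pol} applies to all these vertices, although the faces of adjacent polyhedra $P_v$ need not be isometric. In this form it is an analogue, for compact polyhedra, of Casson's conjecture on angle structures \cite{FG11}.

For example, take a non-positively curved cubulation of a compact hyperbolic $3$-manifold $M$. If the link of a vertex has no empty square, its Gauss image is a right-angled polyhedron. The volume of such a polyhedron is at least that of the right-angled dodecahedron, $v_0=4.306\ldots$ \cite{Ino08}. So there are at most $\vol(M)/v_0$ such vertices. The bound is attained by the cubulation dual to a tiling of $M$ by right-angled dodecahedra.

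\section{General case}\label{sec:gen}

We now prove Theorem~\ref{thm:main}. Let $X$ be the universal cover of $N$ and $X_\reg$ its smooth part. We construct an equivariant map $\psi:\H^d\to X$ such that the image of the hyperbolic volume has density almost at least $\kappa$. For functions of bounded variation we refer to \cite{AFP00}.

\subsection{Trace energy}

The \emph{trace norm} $\|A\|$ of a linear map between Euclidean spaces is the sum of its singular values. A seminorm $p$ on a Euclidean space is \emph{Euclidean} if $p(v)=|Av|$ for some $A$. We then write $\|p\|=\|A\|$. This is the minimum of $\sum p(e_i)$ over orthonormal bases.

\begin{lemma}\label{lem:seminorm}
Let $p,p_0,p_1$ be Euclidean seminorms. If $p\geq p_0+p_1$, then $\|p\|\geq\|p_0\|+\|p_1\|$. If $p\leq p_0+p_1$, then $\|p\|\leq\|p_0\|+\|p_1\|$.
\end{lemma}
\begin{proof}
The first statement follows from the description as a minimum. For the second, write $p(v)=|Av|$ and $p_i(v)=|A_iv|$ with positive semi-definite matrices. By continuity we can assume that $Z=A_0+A_1$ is invertible. Choose a basis $(v_k)$, orthonormal for $\langle Z\cdot,\cdot\rangle$, such that $A_0v_k=a_kZv_k$ with $0\leq a_k\leq1$. Then $\sum v_k\otimes v_k=Z^{-1}$ and $p(v_k)\leq|Zv_k|$. By the Cauchy--Schwarz inequality,
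$$(\tr A)^2\leq\tr Z\cdot\tr(AZ^{-1}A)=\tr Z\sum_k p(v_k)^2\leq\tr Z\sum_k|Zv_k|^2=(\tr Z)^2.\qedhere$$
\end{proof}

A Lipschitz map $\psi:\H^d\to X$ has a metric differential $\md\psi$ at almost every point \cite{Kir94}. In a CAT(0) space, the sum of the squares of the diagonals of a quadrilateral is at most the sum of the squares of its sides. So $\md\psi$ satisfies the parallelogram law and is a Euclidean seminorm. We write $\|d\psi\|=\|\md\psi\|$.

Fix an equivariant Lipschitz map $\psi_0:\H^d\to X$, with Lipschitz constant $\Lambda$. It is a quasi-isometry, and it lifts a homotopy equivalence. Fix $\delta>0$, and for equivariant Lipschitz maps let
$$F(\psi)=\int_M\Big(\|d\psi\|+\frac\delta2\dist(\psi,\psi_0)^2\Big).$$
Let $(\psi_k)$ be a minimizing sequence, with $F(\psi_k)=\inf F+\epsilon_k$. For each $z\in X$, the functions $\dist(z,\psi_k)$ are locally bounded in $W^{1,1}$ and in $L^2$. Use a countable dense set of points $z$ and the properness of $X$. After extraction, $\psi_k$ converges almost everywhere to an equivariant measurable map $\psi$. For every Lipschitz map $u:X\to\R^d$, $u\circ\psi_k$ converges to $u\circ\psi$ in $L^1_{\mathrm{loc}}$, and the limit has locally bounded variation. The map $\psi$ is fixed from now on.

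\begin{lemma}\label{lem:Lp}
The function $\rho=\dist(\psi,\psi_0)$ is in $L^p(M)$ for all $p<\infty$.
\end{lemma}
\begin{proof}
The projection of a point $z$ onto the ball $B(z_0,R)$ is $1$-Lipschitz in $z$. It is $3$-Lipschitz in $z_0$, because it is the point of $[z,z_0]$ at distance $(\dist(z,z_0)-R)_+$ from $z$. Replace $\psi_k(y)$ by its projection onto $B(\psi_0(y),R)$, and write $\rho_k=\dist(\psi_k,\psi_0)$. By Lemma~\ref{lem:seminorm}, $\|d\psi_k\|$ increases by at most $3d\Lambda$, and only on $\{\rho_k>R\}$. So
$$\frac\delta2\int_M(\rho_k^2-R^2)_+\leq3d\Lambda\vol\{\rho_k>R\}+\epsilon_k .$$
In the limit, $\frac\delta2\int(\rho^2-R^2)_+\leq3d\Lambda\vol\{\rho\geq R\}$. Hence $\vol\{\rho^2\geq s\}$ is at least halved each time $s$ increases by $12d\Lambda/\delta$.
\end{proof}

\subsection{Contraction toward a point}

Fix $x\in X_\reg$ and identify $T_xX$ with $\R^d$. For $z\in X$, let $\log_xz$ be the initial velocity of the geodesic $[0,1]\to X$ from $x$ to $z$. The map $\log_x$ is $1$-Lipschitz and gives normal coordinates near $x$. Put
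$$\Phi=\log_x\circ\,\psi,\qquad\Phi_k=\log_x\circ\,\psi_k,\qquad\Phi_0=\log_x\circ\,\psi_0,$$
where $k\geq1$. We denote by $\|D\Phi\|$ the variation measure of $\Phi$ for the trace norm, and by $\nabla\Phi$ its approximate differential.

Choose a large constant $C_0$, then a small radius $r>0$. For $|\xi|<r$ consider the Euclidean structure on $\R^d$ given by
$$G_\xi(w)=|w|^2+\Rm_x(\xi,w)-C_0|\xi|^3|w|^2 .$$
Let $\|A\|_{G}$ be the trace norm of $A$ when the target is endowed with $G$. Define
$$q=\big(\|\nabla\Phi\|_{G_\Phi}-\|\nabla\Phi\|\big)_+\ \text{ on }\{|\Phi|<r\},\qquad q=0\ \text{ elsewhere}.$$
This is the term that carries the curvature of $X$. A ball of $\H^d$ is \emph{small} if its closure embeds in $M$.

\begin{lemma}\label{lem:first}
For every Lipschitz function $\eta\geq0$ with compact support in a small ball,
\begin{equation}\label{eq:first}
\int\eta\,d\|D\Phi\|+\int\eta\,\big(q+\delta|\Phi|^2-\delta\,\Phi\cdot\Phi_0\big)\leq\int|\Phi|\,|\nabla\eta| .
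\end{equation}
\end{lemma}
\begin{proof}
Let $c_s(z)$ be the point of $[z,x]$ at distance $s\dist(z,x)$ from $z$. For small $t>0$, define $\psi_k^t(y)=c_{t\eta(y)}(\psi_k(y))$ on the ball. Extend it equivariantly to the translates of the ball, and by $\psi_k$ elsewhere. We work at a point $y$ of differentiability and write $s=t\eta(y)\leq\frac14$.

If $|\Phi_k(y)|\geq r$, let $p_s=(1-s)\md\psi_k$. Otherwise let $p_s$ be the metric differential at $y$ of $c_s\circ\psi_k$, with $s$ frozen. The map $c_s$ is $(1-s)$-Lipschitz, so in both cases
$$\md\psi^t_k(v)\leq p_s(v)+t|\Phi_k|\,|d\eta(v)|,\qquad \md\psi_k(v)\geq p_s(v)+s|d\Phi_k(v)| .$$
In the second case we can do better. In normal coordinates $c_s(\xi)=(1-s)\xi$, and the metric is
$$|w|_\xi^2=|w|^2+\tfrac13\Rm_x(\xi,w)+O(|\xi|^3|w|^2).$$
Take $\xi=\Phi_k(y)$, $w=d\Phi_k(v)\neq0$ and $f(\lambda)=\lambda|w|_{\lambda\xi}$. Then $\md\psi_k(v)-p_s(v)=f(1)-f(1-s)$. For $1-s\leq\lambda\leq1$ and $C_0$ large enough,
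$$f'(\lambda)=|w|+\lambda^2\frac{\Rm_x(\xi,w)}{2|w|}+O(|\xi|^3|w|)\geq(1-2s)\sqrt{G_\xi(w)} .$$

Let $e_k$ be the larger of $\|d\Phi_k\|$ and $\|d\Phi_k\|_{G_{\Phi_k}}$ on $\{|\Phi_k|<r\}$, and $e_k=\|d\Phi_k\|$ elsewhere. By Lemma~\ref{lem:seminorm},
$$\|d\psi_k^t\|\leq\|d\psi_k\|-s(1-2s)e_k+t|\Phi_k|\,|\nabla\eta| .$$
The CAT(0) inequality gives
$$\dist(\psi_k^t,\psi_0)^2\leq(1-s)\rho_k^2+s|\Phi_0|^2-s(1-s)|\Phi_k|^2 .$$
As $\rho_k\geq|\Phi_k-\Phi_0|$, the right side is at most $\rho_k^2-2s(|\Phi_k|^2-\Phi_k\cdot\Phi_0)+s^2|\Phi_k|^2$.

On the ball, $e_k$ and $|\Phi_k|^2$ are bounded in $L^1$. Since $F(\psi_k^t)\geq F(\psi_k)-\epsilon_k$, we obtain
$$\int\eta\,\big(e_k+\delta|\Phi_k|^2-\delta\,\Phi_k\cdot\Phi_0\big)\leq\int|\Phi_k|\,|\nabla\eta|+Ct+\frac{\epsilon_k}t ,$$
with $C$ independent of $k$ and $t$. Let $\nu$ be a weak limit of the measures $e_k\,dy$. Let $k\to\infty$, using Fatou's lemma for $|\Phi_k|^2$, and then $t\to0$. It remains to prove that $\nu\geq\|D\Phi\|+q\,dy$.

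By lower semi-continuity of the variation, $\nu\geq\|D\Phi\|$. So it suffices to show that the density of $\nu$ is at least $\|\nabla\Phi\|_{G_\Phi}$ almost everywhere on $\{|\Phi|<r\}$. Fix $|\xi_0|<r$ and a small $\sigma>0$, and let $|\cdot|_0$ be the norm of $G_{\xi_0}$. The map
$$u(\xi)=\min\big(|\xi-\xi_0|_0,\,(2\sigma-|\xi-\xi_0|_0)_+\big)\,\frac{\xi-\xi_0}{|\xi-\xi_0|_0}$$
is $1$-Lipschitz for $|\cdot|_0$. It is a translation on the ball of radius $\sigma$ about $\xi_0$, and it vanishes outside the ball of radius $2\sigma$. Hence $e_k\geq(1-C\sigma)\|d(u\circ\Phi_k)\|_{G_{\xi_0}}$, and so $\nu\geq(1-C\sigma)\|D(u\circ\Phi)\|_{G_{\xi_0}}$. The density of $\nu$ is therefore at least $(1-C\sigma)\|\nabla\Phi\|_{G_{\xi_0}}$ almost everywhere on $\{|\Phi-\xi_0|_0<\sigma\}$. We conclude by taking countably many $\xi_0$ and $\sigma$.
\end{proof}

\subsection{Harmonic spinors}

On the exterior algebra $\Lambda^*\R^d$, let $c(v)=v\wedge-\,\iota_v$ and $\hat c(w)=w\wedge+\,\iota_w$. Then $c(v)$ is skew, $\hat c(w)$ is symmetric, they anticommute, $c(v)^2=-|v|^2$ and $\hat c(w)^2=|w|^2$. The group $\mathrm{Spin}(d)$ acts through $c$ and commutes with $\hat c$. Let $E$ be the associated $\mathbb Z/2$-graded bundle over $\H^d$, and $D$ its Dirac operator. For $w\in T_xX=\R^d$, the endomorphism $\hat c(w)$ of $E$ is parallel. The Lichnerowicz formula is
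\begin{equation}\label{eq:lich}
D^2=\nabla^*\nabla-\tfrac14d(d-1).
\end{equation}

For a smooth map $\Theta:\H^d\to\R^d$ we have $D\hat c(\Theta)+\hat c(\Theta)D=\sum c(e_i)\hat c(d\Theta(e_i))$. In the bases of the singular value decomposition, we see that this operator has norm at most $\|d\Theta\|$. By approximation, for $\Theta$ of locally bounded variation and $\Psi$ a smooth section with compact support,
\begin{equation}\label{eq:cross}
2\Big|\int\langle D\Psi,\hat c(\Theta)\Psi\rangle\Big|\leq\int|\Psi|^2\,d\|D\Theta\| .
\end{equation}

For $L\geq1$, consider the operator
$$\mathcal D_L=D+L\,\hat c(\Phi).$$
Its domain is the space $\mathcal H$ of $H^1$ sections $\Psi$ such that $|\Phi_0|\Psi\in L^2$. Smooth sections with compact support are dense in $\mathcal H$. We write $|\cdot|_2$ for the $L^2$ norm. A \emph{small partition} is a locally finite family of Lipschitz functions $\chi_a$, each with compact support in a small ball, such that $\sum\chi_a^2=1$ and $\sum|\nabla\chi_a|^2$ is bounded.

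\begin{lemma}\label{lem:spinor}
For each $L\geq1$ there is $\Psi_L\in\mathcal H$ with $\mathcal D_L\Psi_L=0$ and $|\Psi_L|_2=1$. For every small partition,
\begin{equation}\label{eq:key}
L\int\big(q+\delta|\Phi|^2\big)|\Psi_L|^2\leq\frac{d(d-1)}4+\frac{\delta d\Lambda}2+\int\sum_a|\nabla\chi_a|^2\,|\Psi_L|^2 .
\end{equation}
In particular there is a constant $C$, independent of $L$, such that
\begin{equation}\label{eq:tight}
L\int|\Phi|^2|\Psi_L|^2\leq C,\qquad|\nabla\Psi_L|_2^2\leq CL .
\end{equation}
\end{lemma}
\begin{proof}
The existence of $\Psi_L$ is Sublemma~\ref{sub:index}. Let $\Psi$ be smooth, with compact support in a small ball. By \eqref{eq:lich} and \eqref{eq:cross},
$$|\mathcal D_L\Psi|_2^2+\frac{d(d-1)}4|\Psi|_2^2\geq\int\big(|\nabla\Psi|^2+L^2|\Phi|^2|\Psi|^2\big)-L\int|\Psi|^2\,d\|D\Phi\| .$$
Apply \eqref{eq:first} with $\eta=|\Psi|^2$, and note that
$$L|\Phi|\,|\nabla\eta|\leq|\nabla\Psi|^2+L^2|\Phi|^2|\Psi|^2 .$$
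The leading terms cancel, and we are left with
\begin{equation}\label{eq:local}
L\int\big(q+\delta|\Phi|^2-\delta\,\Phi\cdot\Phi_0\big)|\Psi|^2\leq|\mathcal D_L\Psi|_2^2+\frac{d(d-1)}4|\Psi|_2^2 .
\end{equation}
This extends to $H^1$ sections with compact support in a small ball. Indeed $\Phi$ is locally in every $L^p$ by Lemma~\ref{lem:Lp}, and Fatou's lemma applies to the term with $q$.

Apply \eqref{eq:local} to the sections $\chi_a\Psi_L$, for which $\mathcal D_L(\chi_a\Psi_L)=c(\nabla\chi_a)\Psi_L$, and sum over $a$. The map $\Phi_0$ is $\Lambda$-Lipschitz, so \eqref{eq:cross} with $\Theta=\Phi_0$ extends to $\mathcal H$. It gives
$$L\int\Phi\cdot\Phi_0\,|\Psi_L|^2=L\int\langle\hat c(\Phi)\Psi_L,\hat c(\Phi_0)\Psi_L\rangle=-\int\langle D\Psi_L,\hat c(\Phi_0)\Psi_L\rangle\leq\frac{d\Lambda}2 .$$
This proves \eqref{eq:key}, and the first bound in \eqref{eq:tight}. The second bound follows from \eqref{eq:lich} and $|D\Psi_L|=L|\Phi||\Psi_L|$.
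\end{proof}

\begin{sublemma}\label{sub:index}
The operator $\mathcal D_L:\mathcal H\to L^2$ is well defined and has a non-trivial kernel.
\end{sublemma}
\begin{proof}
The function $|\Phi_0|=\dist(x,\psi_0)$ is proper, so $\mathcal H$ embeds compactly in $L^2$. By \eqref{eq:lich} and \eqref{eq:cross}, the graph norm of $D+L\hat c(\Phi_0)$ is equivalent to the norm of $\mathcal H$. As $\H^d$ is complete, this operator is self-adjoint on $\mathcal H$, with compact resolvent.

Its graded index is, up to sign, the degree of the proper map $\Phi_0$. This is the index theorem for Dirac operators with a potential, see \cite{Cal78,Ang93}. One can also obtain it as follows. Replace $\Phi_0$ by a smooth Lipschitz map at bounded distance, with non-degenerate zeros. The index does not change, and it does not depend on $L$. For large $L$, Witten's localization \cite{Wit82}, \cite[Chapter~4]{Zha01} computes it as the sum of the signs of the Jacobian at the zeros.

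Now $\psi_0$ has degree $\pm1$, as it lifts a homotopy equivalence of compact manifolds. So has $\log_x$, which is proper, vanishes only at $x$, and is a homeomorphism near $x$. Hence the index is $\pm1$.

Finally $|\Phi-\Phi_0|\leq\rho$, and $\rho$ is $\Gamma$-invariant and belongs to $L^{2d}(M)$. By the H\"older and Sobolev inequalities on unit balls, for each $\epsilon>0$ we have $|\rho\Psi|_2\leq\epsilon|\nabla\Psi|_2+C_\epsilon|\Psi|_2$. So $\hat c(\Phi-\Phi_0)$ is compact from $\mathcal H$ to $L^2$. One of the two graded parts of $\mathcal D_L$ therefore has index $1$.
\end{proof}

\subsection{Total curvature inequality}

Let $\mu$ be the image of the hyperbolic volume under $\psi$. It is the lift of a measure of mass $\vol(M)$ on $N$. Let $m$ be the density of its absolutely continuous part on $X_\reg$.

In normal coordinates, $\psi$ is approximately differentiable almost everywhere on $\psi^{-1}(X_\reg)$. By \cite[3.1.16]{Fed69}, up to a null set, $\psi^{-1}(X_\reg)$ is a countable disjoint union of Borel sets on each of which $\psi$ agrees with a $C^1$ map. The points where the Jacobian vanishes have a null image, so they only contribute to the singular part of $\mu$. We split the rest into countably many disjoint Borel sets $\Omega_j$, on each of which $\psi$ is bi-Lipschitz and agrees with a $C^1$ diffeomorphism between open sets.

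For $x\in X_\reg$, let $J(x)$ be the set of $j$ such that $x=\psi(y_j)$ for some $y_j\in\Omega_j$. Let $A_j$ be the differential at $y_j$ of the corresponding diffeomorphism. By the change of variables formula and Lebesgue's differentiation theorem, almost every $x\in X_\reg$ is \emph{generic} in the following sense:
\begin{itemize}
\item $\mu$ has at $x$ the finite density $m(x)=\sum_{j\in J(x)}|\det A_j|^{-1}$;
\item for $j\in J(x)$, the image of the volume of $\Omega_j$ has density $|\det A_j|^{-1}$ at $x$, and $y_j$ is a density point of $\Omega_j$.
\end{itemize}
A priori $J(x)$ could be empty, since $\psi$ may be discontinuous.

\begin{proposition}\label{prop:density}
If $x$ is generic, there is $j\in J(x)$ such that
$$\big(\kappa(x)\,|\det A_j|\big)^{2/d}\leq1+\frac{2\delta\Lambda}{d-1}.$$
\end{proposition}
\begin{proof}
We let $L\to\infty$ in Lemma~\ref{lem:spinor}.

\emph{The spinors concentrate at the points $y_j$.} Let $Z=\{|\Phi|<R/\sqrt L\}$, which is the preimage of $B(x,R/\sqrt L)$. By \eqref{eq:tight}, the mass of $|\Psi_L|^2$ outside $Z$ is at most $C/R^2$. For a finite subset $I$ of $J(x)$, let
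$$Z_I=Z\setminus\bigcup_{j\in I}\Omega_j,\qquad m_I=\sum_{j\in J(x)\setminus I}|\det A_j|^{-1}.$$
As $x$ is generic, $\vol(Z_I)\leq(Cm_I+o(1))R^dL^{-d/2}$. By the H\"older and Sobolev inequalities and \eqref{eq:tight},
$$\int_{Z_I}|\Psi_L|^2\leq CL\vol(Z_I)^{2/d}\leq CR^2m_I^{2/d}+o(1).$$
Moreover $Z\cap\Omega_j\subset B(y_j,C_jR/\sqrt L)$. Given $\epsilon>0$, choose first $R$ large and then $I$ with $m_I$ small. We find $R'$ such that, for large $L$, all but $\epsilon$ of the mass lies in the balls $B(y_j,R'/\sqrt L)$, $j\in I$. In particular $J(x)$ is not empty.

\emph{The limits are Gaussian.} Trivialize $E$ by radial parallel transport from $y_j$, and consider the sections $L^{-d/4}\Psi_L(\exp_{y_j}(z/\sqrt L))$, $z\in\R^d$. By \eqref{eq:tight} they are locally bounded in $H^1$. Along a subsequence, and for all $j$, they converge to a section $\Psi^j$, weakly in $H^1_{\mathrm{loc}}$, strongly in $L^2_{\mathrm{loc}}$ and almost everywhere. By the first step, the masses $\nu_j=|\Psi^j|_2^2$ have sum $1$, and the measures $|\Psi_L|^2dy$ converge to $\sum\nu_j\delta_{y_j}$.

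Since $y_j$ is a density point of $\Omega_j$, the rescaled potential $\sqrt L\,\Phi(\exp_{y_j}(z/\sqrt L))$ converges locally in measure to $A_jz$. Its product with the rescaled section is bounded in $L^2$ by \eqref{eq:tight}, so this product converges weakly. Hence $(D+\hat c(A_jz))\Psi^j=0$ on the Euclidean space $\R^d$.

Choose orthonormal bases with $A_je_i=\theta_if_i$ and $\theta_i>0$. Squaring the operator, we get
$$\Big(-\Delta+\sum_i\theta_i^2z_i^2+\sum_i\theta_i\,c(e_i)\hat c(f_i)\Big)\Psi^j=0 .$$
The last sum is a constant symmetric matrix, bounded below by $-\sum\theta_i$. The lowest eigenvalue of the harmonic oscillator is $\sum\theta_i$. Therefore $|\Psi^j|^2$ is a multiple of $\exp(-\sum\theta_iz_i^2)$.

\emph{The curvature term.} Almost everywhere on $\Omega_j$, $\nabla\Phi$ is the differential of a $C^1$ map, and this differential tends to $A_j$ at $y_j$. The function $(A,G)\mapsto\|A\|_G$ is smooth near $(A_j,\mathrm{Id})$. At this point, its derivative with respect to $G$ in the direction $G'$ is $\frac12\sum\theta_iG'(f_i,f_i)$. So, locally in measure,
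$$L\,q\big(\exp_{y_j}(z/\sqrt L)\big)\longrightarrow\frac12\sum_i\theta_i\,\Rm_x(A_jz,f_i).$$
Under the Gaussian above, the vector $A_jz=\sum\theta_lz_lf_l$ has independent components of variances $\theta_l/2$. Hence, by \eqref{eq:kappa}, the mean of the right side is
$$\frac14\sum_{i,l}\theta_i\theta_l\,\Rm_x(f_l,f_i)=\frac14\,S\Big(\sum_i\theta_if_i\otimes f_i\Big)\geq\frac{d(d-1)}4\big(\kappa(x)|\det A_j|\big)^{2/d}.$$
As $q\geq0$, Fatou's lemma gives
\begin{equation}\label{eq:gain}
\liminf\ L\int q\,|\Psi_L|^2\geq\frac{d(d-1)}4\sum_j\nu_j\big(\kappa(x)|\det A_j|\big)^{2/d}.
\end{equation}

\emph{The partition term.} Fix a small partition whose supports lie in balls of radius at most half the injectivity radius of $M$. Given $\epsilon>0$, take $I$ finite with $\sum_{j\notin I}\nu_j<\epsilon$. Compose the $\chi_a$ with a $2$-Lipschitz map of $\H^d$ that collapses a tiny ball around each $y_j$, $j\in I$, and is the identity outside the doubled balls. We get a small partition that is constant near these points, and for which $\sum|\nabla\chi_a|^2$ is bounded independently of $\epsilon$. For this partition the last term of \eqref{eq:key} has upper limit at most $C\epsilon$.

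Combining \eqref{eq:key} and \eqref{eq:gain} and letting $\epsilon\to0$, we obtain
$$\sum_j\nu_j\big(\kappa(x)|\det A_j|\big)^{2/d}\leq1+\frac{2\delta\Lambda}{d-1}.$$
As $\sum\nu_j=1$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At a generic point, $m(x)\geq|\det A_j|^{-1}$ for every $j\in J(x)$. By Proposition~\ref{prop:density},
$$\int_{N_\reg}\kappa\leq\Big(1+\frac{2\delta\Lambda}{d-1}\Big)^{d/2}\int_{N_\reg}m\leq\Big(1+\frac{2\delta\Lambda}{d-1}\Big)^{d/2}\vol(M).$$
The constant $\Lambda$ does not depend on $\delta$. Let $\delta\to0$.
\end{proof}

\paragraph{Remark on scalar curvature}
Apart from compactness, the only property of the metric of $M$ used in this section is the lower bound on $D^2$ given by \eqref{eq:lich}. The universal cover is spin because it is contractible. So Theorem~\ref{thm:main} remains true, with the same proof, when $M$ is any compact Riemannian manifold homotopy equivalent to $N$ with scalar curvature at least $-d(d-1)$. For $N$ hyperbolic this is the inequality conjectured in \cite{Sch89}; compare the bound by simplicial volume in \cite{OAI26}. That special case is not our subject, and we do not pursue it.

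\paragraph{Remark on equality cases}
We have described equality in Theorem~\ref{thm:main} for smooth metrics with negative curvature operator. This suffices for the Weyl problem, and for $d=3$ it covers all negatively curved metrics. For $d\geq4$ we have not shown that equality and negative sectional curvature force the curvature operator to be negative. Nor have we shown that equality in Theorem~\ref{thm:pol} characterizes the polyhedral convex Cauchy hypersurfaces. We expect both to be true.

\end{document}
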